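\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\cube{\{-1,1\}^n}
\newcommand\inner[2]{\langle #1,#2\rangle}
\newcommand\Ent{{\sf Ent}}
\newcommand\val{{\sf val}}
\newcommand\var{{\sf var}}
\newcommand\kl{{\sf kl}}
\newcommand\M{{\sf M}}
\newcommand\tv{d_{\rm TV}}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{Collective Coin Flipping with One-Bit Messages\\ Takes $\Theta(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
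In collective coin flipping, $n$ players try to agree on a random bit, while an unknown coalition of
them cheats. We study the model in which each honest player broadcasts one random bit per round.
The number of rounds needed to withstand a coalition of linear size was known to be at least
$\log^* n-O(1)$ and at most $O(\log n)$. For two rounds, the known bounds on the largest tolerable
coalition were $n/(\log n)^{1+o(1)}$ and $O(n/\log\log n)$.

We close these gaps, improving both the attacks and the protocols.
\begin{enumerate}
\item The largest coalition that a $k$-round protocol can withstand has size
$\Theta\big(n/(\log n)^{2/(2k-1)}\big)$, with constants that do not depend on $k$.
\item For every fixed $0<\beta<1/2$, withstanding $\beta n$ players takes $\Theta(\log\log n)$ rounds.
The same holds for leader election.
\end{enumerate}
The attack resembles the method by which Kelman, Kindler, Lifshitz, Minzer and Safra passed the
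logarithmic barrier of the KKL theorem: partition the variables at random, and apply
hypercontractivity to the Fourier coefficients of restrictions.
\end{abstract}

\section{Introduction}
The influence of variables on Boolean functions entered computer science through the collective coin
flipping problem of Ben-Or and Linial~\cite{BL}. There are $n$ players, and in each of $k$ rounds every
player broadcasts a bit. A \emph{protocol} is a function $f\colon(\cube)^k\to\{0,1\}$ that turns the
transcript into an outcome. Honest players send independent uniform bits. A coalition $B\subseteq[n]$,
fixed in advance, chooses its bits in each round after seeing everything sent so far, including the
honest bits of that round. Let $\val_b(f,B)$ be the largest probability with which $B$ can make the
outcome equal $b$. How large a coalition can a $k$-round protocol withstand?

\paragraph{Protocols.}
For one round, Ajtai and Linial~\cite{AL} found functions that withstand $\Omega(n/\log^2 n)$ players
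(see also~\cite{Meka,IV}). With enough rounds one can withstand $\beta n$ players for any
$\beta<1/2$~\cite{AN,BN}, and the constant $1/2$ is optimal~\cite{Saks}. Russell and
Zuckerman~\cite{RZ} and Feige~\cite{Feige} achieve this in $\log^* n+O(1)$ rounds, using messages of
$O(\log n)$ bits. Sent bit by bit, these protocols take $O(\log n)$ rounds, and we know of no faster
protocol with one-bit messages. The best earlier two-round protocol we know of appears in the first
version of the paper of Chattopadhyay, Gurumukhani, Ringach and Servedio~\cite{CGRS}. It withstands
$\Omega(n/(\log n(\log\log n)^2))$ players.

\paragraph{Attacks.}
By the KKL theorem~\cite{KKL}, $O(n/\log n)$ players control any one-round protocol. Russell, Saks and
Zuckerman~\cite{RSZ} showed that $O(n/\log^{(2k-1)}n)$ players suffice for $k$ rounds, where
$\log^{(j)}$ is the $j$-fold logarithm. The best earlier bound is $O(n/\log^{(k)}n)$, due to~\cite{CGRS}.
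It implies that linear resilience needs $\log^*n-O(1)$ rounds. Other distributions of messages are
treated in~\cite{FHHHZ}, and recent work~\cite{CG,Friedgut} handles one round with long messages.

\paragraph{The logarithmic barrier.}
The iterated logarithms have a simple source. In the argument of~\cite{RSZ}, a random coalition controls
the later rounds with some small probability $e^{-a}$, so in the current round it has to force an event
of measure $e^{-a}$. The KKL theorem does this with a random $\delta$-fraction of the players, provided
that $e^{O(a/\delta)}$ specific players also join. So $a$ is exponentiated in every round, and the
argument ends once $a$ exceeds $\log n$. In the study of total influence, a barrier of the same kind was
passed by Bourgain and Kalai~\cite{BK}, and then by Kelman, Kindler, Lifshitz, Minzer and
Safra~\cite{KKLMS}. Here we replace $e^{O(a/\delta)}$ by
$a^{O(1/\delta)}$.

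\subsection{Main results}
Our first result is an attack on an arbitrary protocol.

\begin{thm}\label{thm:attack}
For every $\eps\in(0,1)$ there is $C>0$ such that the following holds for all $n\geq3$ and $k\geq1$.
For every $k$-round protocol $f$ there are $b\in\{0,1\}$ and $B\subseteq[n]$ with
\[
|B|\leq \frac{Cn}{(\log n)^{2/(2k-1)}}\qquad\text{and}\qquad \val_b(f,B)\geq1-\eps .
\]
\end{thm}

Second, this bound is tight for every number of rounds.

\begin{thm}\label{thm:protocol}
For every $\eps\in(0,1)$ there is $c>0$ such that for all $n\geq3$ and $k\geq1$ there is a $k$-round
protocol $f$ with $\val_b(f,B)\leq\frac12+\eps$ for both values of $b$ and all $B$ of size at most
$cn/(\log n)^{2/(2k-1)}$.
\end{thm}

For $k=1$ the two theorems meet at the Ajtai--Linial bound. That case is the base of our induction, and
our subject is $k\geq2$, where both theorems improve on~\cite{CGRS}. The answer is $n/\log^{2/3}n$ for
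two rounds and $n/\log^{2/5}n$ for three. Third, we determine the number of rounds needed against
coalitions of linear size.

\begin{thm}\label{thm:rounds}
For every $\beta\in(0,1/2)$ there is $\eps_0>0$ such that the following holds for each fixed
$\eps\in(0,\eps_0]$. The least number of rounds in a protocol $f$ satisfying $\val_b(f,B)<1-\eps$ for
both $b$ and all $|B|\leq\beta n$ is $\Theta(\log\log n)$.
\end{thm}

The attack rests on the following statement about rare events. We write $R\subseteq_\delta[n]$ for a
random set that contains each element independently with probability $\delta$. The uniform measure is
$\mu$, and $\nu_S$ is the marginal of a distribution $\nu$ on the coordinates in $S$.

\begin{thm}\label{thm:rare}
There is an absolute constant $C$ for which the following holds. Let $\delta\in(0,1]$, $a\geq2$ and
$\xi,\eta\in[1/a,1]$, and let $A\subseteq\cube$ satisfy $\mu(A)\geq e^{-a}$. Then with probability at
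least $\exp(-a^{C/\delta})$ over $B\subseteq_\eta[n]$, there is a distribution $\nu$ supported on $A$
such that
\begin{equation}\label{eq:hide}
\E_{R\subseteq_\delta[n]}\Big[\tv\big(\nu_{[n]\setminus(B\cup R)},\,\mu_{[n]\setminus(B\cup R)}\big)\Big]\leq\xi .
\end{equation}
\end{thm}

Inequality~\eqref{eq:hide} says that the coalition $B\cup R$ can essentially make the transcript of a
round follow the law $\nu$, and so force $A$. Since $\nu$ does not depend on $R$, the transcript reveals
almost nothing about $R$, and the same $R$ can be used in every round. This is why the constant in
Theorem~\ref{thm:attack} is independent of $k$.

\begin{remark}
The protocols in this paper are built by the probabilistic method and are not explicit. As
in~\cite{RSZ,CGRS}, the lower bounds assume that the honest bits are uniform. We have not optimized the
dependence on $\eps$.
\end{remark}

\subsection{An application to leader election}
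A leader election protocol outputs a player. It is resilient against $\beta n$ players if, for every such
coalition and every strategy, the output is honest with probability bounded away from $0$.

\begin{corollary}\label{cor:leader}
For every fixed $\beta\in(0,1/2)$, the least number of rounds in a leader election protocol with one-bit
messages that is resilient against $\beta n$ players is $\Theta(\log\log n)$.
\end{corollary}

\paragraph{Ideas taken from earlier work.}
Section~\ref{sec:idea} compares our argument with that of~\cite{KKLMS}. Backward induction with random
coalitions is due to~\cite{RSZ}, and splitting a coalition into a common part and a small specialized
part is central in~\cite{CGRS}. Applying the log-Sobolev inequality to martingale differences is the
approach to KKL of Rossignol~\cite{Rossignol} and of Falik and Samorodnitsky~\cite{FS}. Extremal functions
for log-Sobolev functionals go back to Rothaus~\cite{Rothaus}, and Lemma~\ref{lem:extremal} applies the
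classical ground state substitution to one of them. Our saturated functions are analogous to the global
functions of~\cite{KLLM}, and the test functions in Section~\ref{sec:base} are Talagrand's~\cite{Talagrand}.
The protocols combine random CNF formulas as in~\cite{BKK}, covering by random shifts as
in~\cite{Lautemann}, and the selection of committees by samplers as in~\cite{Zuckerman,RZ}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects standard facts, and Section~\ref{sec:tools} proves two lemmas on
restrictions. Section~\ref{sec:main} contains the main technical result, from which
Section~\ref{sec:rare} derives Theorem~\ref{thm:rare}. Theorem~\ref{thm:attack} is proved in
Section~\ref{sec:attack}. The protocols, and the remaining results, are in Section~\ref{sec:protocols}.

\section{Preliminaries}\label{sec:prelim}
\paragraph{Notations.}
Logarithms are natural unless a base is shown. Unmarked expectations, norms and inner products on $\cube$
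are with respect to $\mu$. The point $x^{\oplus j}$ is $x$ with its $j$th bit flipped. We often use that
the union of independent sets $R\subseteq_s[n]$ and $R'\subseteq_t[n]$ is stochastically dominated by a
set $R''\subseteq_{s+t}[n]$, when $s+t\leq1$.

\subsection{Influences and entropy}
We write $g=\sum_S\widehat g(S)\chi_S$ for the Fourier expansion (see~\cite{ODonnell}). Let
$D_jg(x)=\frac12(g(x)-g(x^{\oplus j}))$ and $\partial_jg=x_jD_jg$, and let $L=\sum_jD_j$. The total
influence of $g$ is
\[
I[g]=\sum_j\|D_jg\|_2^2=\inner{g}{Lg}=\sum_S|S|\,\widehat g(S)^2 .
\]
For $G\geq0$ let $\Ent_\nu(G)=\E_\nu[G\log G]-\E_\nu[G]\log\E_\nu[G]$, and let $\Ent=\Ent_\mu$. We use
hypercontractivity in the form of the log-Sobolev inequality.

\begin{thm}[\cite{Gross}]\label{thm:lsi}
Every $g\colon\cube\to\R$ satisfies $\Ent(g^2)\leq2I[g]$.
\end{thm}

The relative entropy of $\nu$ with respect to $\tau$ is $D(\nu\|\tau)=\E_\nu\log(\nu/\tau)$. We use the
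chain rule, Pinsker's inequality $\tv^2\leq D/2$, and the variational inequality
$\log\E_\tau[e^W]\geq\E_\nu[W]-D(\nu\|\tau)$. If $\kl(\rho)$ is the relative entropy of a $\pm1$ bit of
mean $\rho$ with respect to a uniform bit, then
\begin{equation}\label{eq:kl}
\rho^2/2\leq\kl(\rho)\leq\rho^2 .
\end{equation}

\subsection{Coalitions}
For $W\colon\cube\to\R$ and $B\subseteq[n]$, let $\M_BW(x)$ be the maximum of $W(y)$ over the points $y$
that agree with $x$ outside $B$. For a set $A$, let $A^B$ be the set whose indicator is $\M_B1_A$. If
$f_x$ is the protocol that remains after the first round has produced $x$, then
\[
\val_b(f,B)=\E[\M_BW],\qquad\text{where } W(x)=\val_b(f_x,B).
\]
The value can only grow when $B$ grows, since the new members may behave honestly.

The following distributions are Santha--Vazirani sources~\cite{SV} with some unconstrained coordinates.

\begin{definition}
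A distribution $\tau$ of full support on $\cube$ is an \emph{$(H,\gamma)$-source} if
$\big|\E_\tau[x_i\mid x_1,\dots,x_{i-1}]\big|\leq\gamma$ for all $i\notin H$ and all $x_1,\dots,x_{i-1}$.
\end{definition}

\begin{fact}\label{fact:source}
If $\tau$ is an $(H,\gamma)$-source with $0<\gamma\leq1$, then
$\E_\tau[W]\leq\E_{R\subseteq_\gamma[n]}\E[\M_{H\cup R}W]$ for every $W\colon\cube\to\R$.
\end{fact}
\begin{proof}
Sample $R$, and then sample $x_1,\dots,x_n$ in order. Let $\rho$ be the mean of $x_i$ under $\tau$ given
the previous bits. We give $x_i$ the mean $\rho$ if $i\in H$, the mean $\rho/\gamma$ if
$i\in R\setminus H$, and the mean $0$ otherwise. The event $i\in R$ is independent of the previous bits,
so $x$ has law $\tau$. Given $R$, the bits outside $H\cup R$ are uniform. It remains to note that
$W\leq\M_{H\cup R}W$, and that the latter depends only on these bits.
\end{proof}

\subsection{Two results on one round}
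\begin{fact}[\cite{BL}; see {\cite[Section 2.2]{CG}} for a proof]\label{fact:mono}
For every $f\colon\cube\to\{0,1\}$ there is a monotone $f'\colon\cube\to\{0,1\}$ with
$\val_b(f',B)\leq\val_b(f,B)$ for all $b$ and $B$.
\end{fact}

\begin{thm}[\cite{AL}, in the form proved in~\cite{IV}]\label{thm:AL}
There is a constant $C_{\rm AL}$ such that for every large $n$ there is $f\colon\cube\to\{0,1\}$ with
$\val_b(f,B)\leq\frac12+o(1)+C_{\rm AL}|B|\log^2n/n$ for all $b$ and $B$.
\end{thm}
The construction in~\cite{IV} covers a sequence of values of $n$ whose consecutive ratios are bounded.
Dummy variables cover the other values.

\section{Restrictions, biases and extremal functions}\label{sec:tools}
Throughout this section $g\colon\cube\to(0,\infty)$ has $\|g\|_2=1$, and $\nu$ is the distribution with
density $g^2$. For a function $u$ define the weighted total influence
\[
I_g[u]=\sum_{j=1}^n\E_x\big[g(x)g(x^{\oplus j})\,D_ju(x)^2\big].
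\]

\subsection{Biases of restrictions}
The \emph{bias} $\rho_i(x)$ is the mean of the $i$th bit under $\nu$, given that the previous bits are
$x_1,\dots,x_{i-1}$. It is a degree-one Fourier coefficient of a restriction of $g^2$, divided by the
mean of that restriction. The next lemma treats these coefficients as functions of the restricted
variables, and bounds their combined influence.

\begin{lemma}\label{lem:biases}
We have $\sum_i\E_\nu[\rho_i^2]\leq4I[g]$ and $\sum_iI_g[\rho_i]\leq4I[g]$.
\end{lemma}
\begin{proof}
By~\eqref{eq:kl}, the chain rule and Theorem~\ref{thm:lsi},
$\sum_i\E_\nu[\rho_i^2]\leq2\sum_i\E_\nu[\kl(\rho_i)]=2\Ent(g^2)\leq4I[g]$.

For the second bound we use that for $s,t\in[-1,1]$,
\begin{equation}\label{eq:hellinger}
1-\tfrac12\Big(\sqrt{(1+s)(1+t)}+\sqrt{(1-s)(1-t)}\Big)\geq\tfrac18(s-t)^2 .
\end{equation}
Indeed, write $s=\cos2\theta$ and $t=\cos2\theta'$ with $\theta,\theta'\in[0,\pi/2]$. The left hand side is
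$1-\cos(\theta-\theta')\geq\frac12\sin^2(\theta-\theta')$, while $|s-t|\leq2|\sin(\theta-\theta')|$.

Let $g_i=\E[g^2\mid x_1,\dots,x_i]^{1/2}$, so that $g_i^2=g_{i-1}^2(1+\rho_ix_i)$. Fix $j$, and put
$T_i=\E[g_i(x)g_i(x^{\oplus j})]$. For $i>j$, averaging over $x_i$ and using~\eqref{eq:hellinger} gives
\[
T_{i-1}-T_i\geq\tfrac12\E\big[g_{i-1}(x)g_{i-1}(x^{\oplus j})\,D_j\rho_i(x)^2\big]
\geq\tfrac12\E\big[g(x)g(x^{\oplus j})\,D_j\rho_i(x)^2\big].
\]
The last step is Cauchy--Schwarz conditioned on $x_1,\dots,x_{i-1}$. For $i\leq j$ we have
$D_j\rho_i=0$. Also $T_j\leq1$ and $1-T_n=2\|D_jg\|_2^2$, so
\[
\sum_i\E\big[g(x)g(x^{\oplus j})\,D_j\rho_i(x)^2\big]\leq2(T_j-T_n)\leq4\|D_jg\|_2^2 .
\]
Summing over $j$ completes the proof.
\end{proof}

\subsection{Choosing the function extremally}
To make use of Lemma~\ref{lem:biases} we need a log-Sobolev inequality for $\nu$. A general $\nu$ has
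none with a bounded constant, but an extremal one does. For $V\colon\cube\to\R$ and $\|g\|_2=1$ define
\[
Q(g)=I[g]-\tfrac14\Ent(g^2)-\inner{V}{g^2}.
\]

\begin{lemma}\label{lem:extremal}
The minimum of $Q$ on the unit sphere is attained at a strictly positive $g$. For this $g$, every
$u\colon\cube\to\R$ satisfies $\Ent_\nu(u^2)\leq4I_g[u]$.
\end{lemma}
\begin{proof}
The minimum is attained by compactness, and we may take $g\geq0$ since $Q(|g|)\leq Q(g)$. If $g$
vanishes somewhere, then it vanishes at a point $x$ with a neighbor at which it is positive. Raise $g(x)$
to a small $t>0$ and normalize. Then $I[g]$ drops by $\Omega(t)$, while the other two terms change by
$O(t^2\log(1/t))$, contradicting minimality. So $g>0$, and Lagrange multipliers give
\begin{equation}\label{eq:lagrange}
Lg-\tfrac14g\log g^2-Vg=\Lambda g
\end{equation}
for some $\Lambda\in\R$. Taking the inner product with $g$ shows that $\Lambda=Q(g)$.

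By homogeneity assume $\E_\nu[u^2]=1$, so that $\|gu\|_2=1$. The identity
$(ps-qt)^2=(ps^2-qt^2)(p-q)+pq(s-t)^2$, applied on each edge of the cube, gives
$I[gu]=\inner{gu^2}{Lg}+I_g[u]$. Also $\Ent(g^2u^2)=\inner{gu^2}{g\log g^2}+\Ent_\nu(u^2)$. Together
with~\eqref{eq:lagrange}, these give
\[
Q(gu)=\Lambda+I_g[u]-\tfrac14\Ent_\nu(u^2).
\]
The lemma follows since $Q(gu)\geq\Lambda$.
\end{proof}

\section{The main technical result}\label{sec:main}
\subsection{Proof idea}\label{sec:idea}
Hypercontractivity loses a factor exponential in the degree. The paper~\cite{KKLMS} limits this loss with
three devices.
\begin{enumerate}
\item The Boolean function is paired with a real-valued test function, which may be modified along the way.
\item The Fourier coefficients of a restriction are treated as functions of the restricted variables. The
few that are heavy on average are set aside, and hypercontractivity shows that the others are rarely large.
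\item The variables are partitioned at random, so that each part carries only a small share of the degree.
\end{enumerate}

All three have analogues here, with entropy in the role of Fourier weight. The test function $g$ is the minimizer from
Lemma~\ref{lem:extremal}, and the coefficients are the biases $\rho_i$. The coordinates with heavy biases
join the coalition. A light bias is usually tiny, and by Fact~\ref{fact:source} a sparse random coalition
can imitate it. The log-Sobolev inequality bounds the entropy carried by the rare occasions on which a
light bias is large. This is Theorem~\ref{thm:main}.

The random partition enters in Section~\ref{sec:rare}. Suppose that an event $A$ of measure $e^{-a}$ is
not noticeably helped by $e^{O(m)}$ chosen players together with a sparse random set. We partition the
players into $m$ parts, and show that each part we hide halves the remaining relative entropy of the
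uniform distribution on $A$, up to a small error. So it is enough to hide $O(\log a)$ parts. These form a
$\delta$-fraction of the players when $m=O(\log a/\delta)$, and then $e^{O(m)}=a^{O(1/\delta)}$.

\subsection{Statement and proof}
\begin{thm}\label{thm:main}
Let $V\colon\cube\to\R$ and $v_0>0$. Suppose that some $g_0$ with $\|g_0\|_2=1$ satisfies
$\inner{V}{g_0^2}\geq I[g_0]+v_0$. Then for all $\ell\geq1$ and $\gamma\in(0,1]$ there are a distribution
$\nu$, a set $H\subseteq[n]$ and an $(H,\gamma)$-source $\tau$ such that, writing $v=\E_\nu[V]$,
\[
v\geq v_0,\qquad |H|\leq\frac{8ve^{2\ell}}{\gamma^2},\qquad D(\nu\|\tau)\leq\frac{32v}{\ell}.
\]
\end{thm}
\begin{proof}
Let $g$ be the minimizer from Lemma~\ref{lem:extremal}, and let $\nu$ have density $g^2$. By
Theorem~\ref{thm:lsi},
\[
\tfrac12I[g]-v\leq Q(g)\leq Q(g_0)\leq-v_0 .
\]
Hence $v\geq v_0$ and $I[g]\leq2v$.

\paragraph{The heavy coordinates.}
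Let $\sigma_i^2=\E_\nu[\rho_i^2]$ and $H=\{i: e^\ell\sigma_i>\gamma\}$. Lemma~\ref{lem:biases} gives
$\sum_i\sigma_i^2\leq8v$, and the bound on $|H|$ follows.

\paragraph{The source.}
Call $i$ \emph{large} at $x$ if $|\rho_i(x)|>e^\ell\sigma_i$. This depends only on $x_1,\dots,x_{i-1}$.
Define $\tau$ by giving $x_i$ the conditional mean $0$ when $i$ is large, and $\rho_i(x)$ otherwise. Then
$\tau$ is an $(H,\gamma)$-source, and by the chain rule and~\eqref{eq:kl},
\[
D(\nu\|\tau)\leq\sum_i\E_\nu\big[\rho_i^2\,1_{i\text{ is large}}\big].
\]

\paragraph{Upper bounding the large biases.}
If $\sigma_i=0$, then $i$ is never large. Otherwise put $t=\rho_i^2/\sigma_i^2$, so that
$\Ent_\nu(\rho_i^2)=\sigma_i^2\,\E_\nu[t\log t-t+1]$. The function $t\log t-t+1$ is non-negative, and it
is at least $\ell t$ when $t>e^{2\ell}$. Therefore
$\E_\nu[\rho_i^21_{i\text{ is large}}]\leq\Ent_\nu(\rho_i^2)/\ell$. By Lemmas~\ref{lem:extremal}
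and~\ref{lem:biases},
\[
D(\nu\|\tau)\leq\frac4\ell\sum_iI_g[\rho_i]\leq\frac{16I[g]}{\ell}\leq\frac{32v}{\ell}.\qedhere
\]
\end{proof}

\section{Random partitions and rare events}\label{sec:rare}
\begin{definition}
A function $G\colon\cube\to[0,\infty)$ is \emph{$(h,\gamma,\eps)$-saturated} if
$\E_{R\subseteq_\gamma[n]}\E[\M_{H\cup R}G]\leq e^\eps\E[G]$ for all $H$ of size at most $h$.
A set is saturated if its indicator is.
\end{definition}

In the next two lemmas $a\geq1$, $\gamma,\eps\in(0,1]$, $m$ is a positive integer, and
\begin{equation}\label{eq:h}
h=16\,m\,a\,e^{128m}/\gamma^2 .
\end{equation}

\subsection{A boosted log-Sobolev inequality}
\begin{lemma}\label{lem:boosted}
If $G\colon\cube\to[0,e^a]$ has mean $1$ and is $(h,\gamma,\eps)$-saturated, then
$\Ent(G)\leq\frac1mI[\sqrt G]+4\eps$.
\end{lemma}
\begin{proof}
Let $v_0=m\,\Ent(G)-I[\sqrt G]$. We need to show that $v_0\leq4\eps m$, so assume $v_0>0$. Apply
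Theorem~\ref{thm:main} with $V=m\log(G+\eps)$, $g_0=\sqrt G$ and $\ell=64m$. Since $v\leq\max V\leq2ma$, we
have $|H|\leq h$. By the variational inequality,
\[
\log\E_\tau[G+\eps]\geq\frac vm-D(\nu\|\tau)\geq\frac v{2m}\geq\frac{v_0}{2m}.
\]
On the other hand, Fact~\ref{fact:source} and saturation give $\E_\tau[G+\eps]\leq e^\eps+\eps\leq e^{2\eps}$.
\end{proof}

\subsection{Each part halves the entropy}
\begin{lemma}\label{lem:partition}
Let $A$ be an $(h,\gamma,\eps)$-saturated set with $\mu(A)\geq e^{-a}$, and let $\nu$ be the uniform
distribution on $A$. Then for every integer $0\leq r\leq m$,
\[
\E_{R\subseteq_{r/m}[n]}\big[D(\nu_{[n]\setminus R}\|\mu_{[n]\setminus R})\big]\leq2^{-r}a+4\eps .
\]
\end{lemma}
\begin{proof}
Let $G=1_A/\mu(A)$. For $S\subseteq[n]$ put $G_S=\E[G\mid x_S]$ and
$\psi(S)=\Ent(G_S)=D(\nu_S\|\mu_S)$. For $i\notin T$ put $\Delta_i(T)=\psi(T\cup\{i\})-\psi(T)$. This is
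non-negative, and it increases with $T$ because conditioning reduces Shannon entropy.

We first bound $\psi(S)$ for a fixed $S$. Since $\M_BG_S\leq\E[\M_BG\mid x_S]$ for every $B$, the function
$G_S$ is saturated with the same parameters as $G$. For $i\in S$ write
$G_S=G_{S\setminus\{i\}}\cdot(1+\rho x_i)$, where $\rho\in[-1,1]$ is a function of $x_{S\setminus\{i\}}$. Then
\[
\big\|D_i\sqrt{G_S}\big\|_2^2=\E\Big[G_{S\setminus\{i\}}\frac{1-\sqrt{1-\rho^2}}2\Big]
\leq\E\big[G_{S\setminus\{i\}}\,\kl(\rho)\big]=\Delta_i(S\setminus\{i\}).
\]
So Lemma~\ref{lem:boosted} gives
\begin{equation}\label{eq:psi}
\psi(S)\leq\frac1m\sum_{i\in S}\Delta_i(S\setminus\{i\})+4\eps .
\end{equation}

Now assign each coordinate independently and uniformly to one of the parts $J_1,\dots,J_m$. Let
$S_j=J_1\cup\dots\cup J_j$, and put
\[
\phi_j=\E[\psi(S_j)],\qquad d_j=\sum_{i=1}^n\E\big[\Delta_i(S_j\setminus\{i\})\big].
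\]
The set $S_j\setminus\{i\}$ is independent of the part that contains $i$. Hence~\eqref{eq:psi} gives
$\phi_j\leq\frac1m\cdot\frac jm\,d_j+4\eps\leq d_j/m+4\eps$. For $j<m$, adding the elements of $J_{j+1}$ one
at a time gives
\[
\phi_{j+1}-\phi_j\geq\E\Big[\sum_{i\in J_{j+1}}\Delta_i(S_j)\Big]=\frac{d_j}m .
\]
Together, these imply $\phi_j\leq\frac12\phi_{j+1}+2\eps$. As $\phi_m\leq a$, we get
$\phi_{m-r}\leq2^{-r}a+4\eps$. The complement of $S_{m-r}$ is distributed as $R$.
\end{proof}

\subsection{Saturating an event: proof of Theorem~\ref{thm:rare}}
It remains to show that a random coalition saturates $A$ with a probability that is not too small. We
weight coalitions by a high power of the measure that they achieve. Set
\[
\eps=\frac{\xi^2}3,\quad r=\Big\lceil\log_2\frac a\eps\Big\rceil,\quad m=\Big\lceil\frac r\delta\Big\rceil,\quad
N=\Big\lceil\frac{2a}\eps\Big\rceil,\quad\gamma=\frac\eta N,\quad q=\frac{2(h\log(1/\gamma)+1)}\eps,
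\]
with $h$ as in~\eqref{eq:h}. Since $a\geq2$ and $\xi,\eta\geq1/a$, we have $m=O(\log a/\delta)$, and so
$q\leq a^{O(1/\delta)}$.

Let $Z(t)=\E_{B\subseteq_t[n]}[\mu(A^B)^q]$, which lies in $[e^{-aq},1]$. By the pigeonhole principle there
is $0\leq j<N$ with $Z((j+1)\gamma)\leq e^{\eps q/2}Z(j\gamma)$. Let $\pi$ be the law of
$B\subseteq_{j\gamma}[n]$ reweighted by $\mu(A^B)^q/Z(j\gamma)$, and define
\[
Y(B)=\E_{R\subseteq_\gamma[n]}\Big[\Big(\frac{\mu(A^{B\cup R})}{\mu(A^B)}\Big)^q\Big].
\]
Then $\E_\pi[Y]\leq Z((j+1)\gamma)/Z(j\gamma)\leq e^{\eps q/2}$. So the event $Y(B)\leq2e^{\eps q/2}$ has
$\pi$-probability at least $1/2$. The weights are at most $e^{aq}$, so this event has probability at least
$\frac12e^{-aq}\geq\exp(-a^{C/\delta})$ over $B\subseteq_{j\gamma}[n]$.

Fix such a $B$, and let $|H|\leq h$. The event $H\subseteq R$ has probability at least $\gamma^h$, and
conditioning on it turns $R$ into $H\cup R$. By Jensen's inequality,
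\[
\E_{R\subseteq_\gamma[n]}\Big[\frac{\mu(A^{B\cup H\cup R})}{\mu(A^B)}\Big]
\leq\big(\gamma^{-h}Y(B)\big)^{1/q}\leq e^\eps .
\]
Thus $A^B$ is $(h,\gamma,\eps)$-saturated, and its measure is at least $e^{-a}$.

Let $\nu$ be the law of a uniform point of $A^B$, after it has been changed on $B$ so as to lie in $A$.
Passing to a marginal does not increase relative entropy, and $r/m\leq\delta$. So by
Lemma~\ref{lem:partition}, the marginal of $\nu$ outside $B\cup R$ has expected relative entropy at most
$5\eps$ for $R\subseteq_\delta[n]$. By the inequalities of Pinsker and Jensen, the left hand side
of~\eqref{eq:hide} is at most $\sqrt{5\eps/2}\leq\xi$. Finally, \eqref{eq:hide} remains true when $B$ is
enlarged, so we may raise the density of $B$ from $j\gamma$ to $\eta$.\qed

\section{The attack: proof of Theorem~\ref{thm:attack}}\label{sec:attack}
We argue by induction on the number of rounds, starting from the last one.

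\subsection{Base case}\label{sec:base}
In the last round the coalition does not have to force a prescribed event, as either outcome will do.
This freedom replaces $1/\delta$ by $1/\sqrt\delta$ in the exponent.

\begin{lemma}\label{lem:base}
For every $\eps\in(0,1)$ there is $C_0>0$ such that the following holds. For all $\delta\in(0,1]$ and
$f\colon\cube\to\{0,1\}$ there are $b$ and a set $H$ of size at most $e^{C_0/\sqrt\delta}$ with
$\E_{R\subseteq_\delta[n]}[\val_b(f,H\cup R)]\geq1-\eps$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:mono} we may assume that $f$ is monotone. Set
\[
r=\lceil4\log(2/\eps)\rceil,\qquad K_0=r/\delta,\qquad K=32K_0/\eps,\qquad\lambda=e^{-125\sqrt K}.
\]
We write $F_{B\to+}$ and $F_{B\to-}$ for a function $F$ with the variables of $B$ set to $+1$ and to $-1$
respectively. A greedy choice of players may push $f$ up at one step and down at the next, a difficulty
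also discussed in~\cite{CG}. We avoid it by letting two coalitions compete.

\paragraph{A game.}
Each of two opponents picks a pair $(H,t)$ with $H\subseteq[n]$ and $t\in[0,1]$, at a cost of
$\lambda|H|+K_0t$. The pair generates the random set $H\cup R$, where $R\subseteq_t[n]$. Let $P$ and $N$ be
the sets generated, independently, by the maximizer and the minimizer. Let $f_{P,N}$ be $f$ with the
variables of $P$ set to $+1$ and those of $N\setminus P$ set to $-1$. The payoff is $\E[f_{P,N}]$, minus
the cost of the maximizer, plus the cost of the minimizer.

The strategy spaces are compact and the payoff is continuous, so there is an equilibrium in mixed
strategies. In it, almost surely each opponent pays at most $1$, because a more expensive pair is strictly
worse than $(\emptyset,0)$. In particular $|H|\leq1/\lambda$ and $t\leq1/K_0\leq1/2$. Let
$F(x)=\E_{P,N}[f_{P,N}(x)]$ under the equilibrium. This is a monotone function with values in $[0,1]$.

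Fix $H'\subseteq[n]$ and $t'\leq1/2$, and let $B=H'\cup R'$ with $R'\subseteq_{t'}[n]$. Either opponent could
replace $(H,t)$ by $(H\cup H',t+t')$, and the new set would dominate the union of the old set with $B$. We
have $f_{P\cup B,N}\geq(f_{P,N})_{B\to+}$ and $f_{P,N\cup B}=(f_{P,N})_{B\to-}$. As neither deviation is
profitable,
\begin{equation}\label{eq:equilibrium}
\E_B\E[F_{B\to+}-F]\leq\lambda|H'|+K_0t'
\qquad\text{and}\qquad
\E_B\E[F-F_{B\to-}]\leq\lambda|H'|+K_0t'.
\end{equation}
Taking $H'=\emptyset$ and $t'\to0$ gives $\sum_i\E[\partial_iF]\leq K_0$. Note also that
$0\leq\partial_iF\leq1/2$.

\paragraph{The variance of $F$ is less than $\eps/32$.}
Suppose instead that $\var(F)\geq\eps/32=K_0/K$. Define
$g_i=\sum_{S\ni i}\widehat F(S)\chi_{S\setminus\{i\}}/|S|$. By Parseval,
\[
\sum_i\inner{\partial_iF}{g_i}=\var(F)=\sum_i\big(\|g_i\|_2^2+I[g_i]\big).
\]
By Cauchy--Schwarz, $\var(F)^2\leq K_0\sum_i\inner{\partial_iF}{g_i^2}$, and so
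$K\sum_i\inner{\partial_iF}{g_i^2}\geq\var(F)$. Hence some $g_i\neq0$ satisfies
$K\inner{\partial_iF}{g_i^2}\geq\|g_i\|_2^2+I[g_i]$. Apply Theorem~\ref{thm:main} with
\[
V=K\partial_iF,\qquad g_0=g_i/\|g_i\|_2,\qquad v_0=1,\qquad\ell=\sqrt K,\qquad\gamma=e^{-40\sqrt K}.
\]
Then $1\leq v\leq K/2$ and $|H|\leq4Ke^{82\sqrt K}$.

Let $W=\nu/\tau$. The function $t\log t-t+1$ is non-negative, and it is at least $\frac12t\log t$ for
$t\geq e^2$. Hence $\E_\nu[\log W\cdot1_{W\geq e^2}]\leq2D(\nu\|\tau)$, and
\[
\E_\nu[V\log W]\leq2v+KD(\nu\|\tau)\leq v(2+32\sqrt K).
\]
Jensen's inequality for the probability measure $V\nu/v$ now gives
\[
\E_\tau[V]=\E_\nu[V/W]\geq v\exp\big(-\E_\nu[V\log W]/v\big)\geq e^{-2-32\sqrt K}.
\]
On the other hand, for $B=H\cup\{i\}\cup R$ monotonicity gives
$2\M_{H\cup R}(\partial_iF)\leq F_{B\to+}-F_{B\to-}$. By Fact~\ref{fact:source} and~\eqref{eq:equilibrium},
\[
\E_\tau[V]\leq K\big(\lambda(|H|+1)+K_0\gamma\big)\leq6K^2e^{-40\sqrt K}.
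\]
The last two bounds are incompatible for $K\geq1$.

\paragraph{Forcing an outcome.}
Suppose that $\E[F]\geq1/2$. By Chebyshev's inequality, $\Pr[F<1/4]\leq\eps/2$. Take $r$ independent
samples $(P_l,N_l)$ from the equilibrium, and let $U=\bigcup_lP_l$. Since $f_{U\to+}\geq f_{P_l,N_l}$ for
every $l$,
\[
\Pr_{U,x}[f_{U\to+}(x)=0]\leq\E[(1-F)^r]\leq\eps/2+(3/4)^r\leq\eps .
\]
By averaging, we can fix the pairs $(H_l,t_l)$ of the maximizer so that this probability is still at most
$\eps$. Then $H=\bigcup_lH_l$ has size at most $r/\lambda\leq e^{C_0/\sqrt\delta}$, and
$\sum_lt_l\leq r/K_0=\delta$. So the lemma holds with $b=1$. If $\E[F]<1/2$, the same argument with
$U=\bigcup_lN_l$ and $f_{U\to-}\leq f_{P_l,N_l}$ gives the lemma with $b=0$.
\end{proof}

\subsection{Proof of inductive step}
Fix $\eps$, $k$ and $\delta\in(0,1]$, and set $\xi=\eps/(4k)$ and $\eta=\delta/k$. We say that $B$ is
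\emph{$b$-good} for a $j$-round protocol $f$ if
\[
\E_{R\subseteq_\delta[n]}[\val_b(f,B\cup R)]\geq1-\eps/4-(j-1)\xi,
\]
and \emph{good} if it is $b$-good for some $b$. Supersets of good sets are good. Let $C_0$ be given by
Lemma~\ref{lem:base} for $\eps/4$, let $C_1$ be a large absolute constant, and define
\[
a_1=\frac{4k}{\eps\delta}\,e^{C_0/\sqrt\delta},\qquad a_{j+1}=a_j^{C_1/\delta}.
\]

\begin{claim}\label{claim:induction}
For $1\leq j\leq k$ and every $j$-round protocol, a set $B\subseteq_{j\eta}[n]$ is good with probability at
least $e^{-a_j}$.
\end{claim}
\begin{proof}
For $j=1$, the set $B$ contains the set $H$ of Lemma~\ref{lem:base} with probability
$\eta^{|H|}\geq e^{-a_1}$.

Let $f$ have $j+1\leq k$ rounds, and write $a=a_j$. By induction, $B\subseteq_{j\eta}[n]$ is good for each
$f_x$ with probability at least $e^{-a}$. So with probability at least $e^{-a}/2$, the set $B$ is good for
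at least an $e^{-a}/2$ fraction of the points $x$. In that case there is $b$ for which
\[
A=\{x: B\text{ is $b$-good for }f_x\}
\]
has measure at least $e^{-a}/4\geq e^{-2a}$.

Choose $B'\subseteq_\eta[n]$ independently, and note that $\xi,\eta\geq1/a$. By Theorem~\ref{thm:rare},
with probability at least $\exp(-(2a)^{C/\delta})$ there is $\nu$ supported on $A$ for
which~\eqref{eq:hide} holds with $B'$ in place of $B$. We show that $B\cup B'$ is then $b$-good for $f$.
For a set $R$, put $W_R(x)=\val_b(f_x,B\cup R)$ and $S=[n]\setminus(B'\cup R)$. The function
$\M_{B'\cup R}W_R$ has values in $[0,1]$, depends only on $x_S$, and is at least $W_R$. Hence
\[
\val_b(f,B\cup B'\cup R)\geq\E[\M_{B'\cup R}W_R]\geq\E_\nu[W_R]-\tv(\nu_S,\mu_S).
\]
Now average over $R\subseteq_\delta[n]$. Since $\nu$ does not depend on $R$ and is supported on $A$, the
average of $\E_\nu[W_R]$ is at least $1-\eps/4-(j-1)\xi$. The average of the last term is at most $\xi$.

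So $B\cup B'$ is good with probability at least $\exp(-2a-(2a)^{C/\delta})\geq e^{-a_{j+1}}$, if $C_1$ is
large enough. A set of density $(j+1)\eta$ dominates $B\cup B'$, and the claim follows.
\end{proof}

\subsection{Setting the parameters}
We have $\log a_1\leq C_2k/\sqrt\delta$, where $C_2$ depends only on $\eps$. Therefore
\[
\log a_k\leq C_2k\,C_1^{k-1}\delta^{-(k-1/2)}\leq(C_3/\delta)^{k-1/2},
\qquad\text{where }C_3=\max\{4,\,2C_1,\,C_2^2\}.
\]
Choose $\delta=C_3(2/\log n)^{2/(2k-1)}$. If $\delta>1$, the coalition $[n]$ proves the theorem. Otherwise
$a_k\leq\sqrt n$, and also $\delta n\geq C_3n\min\{1,4/\log^2n\}\geq4\sqrt n$.

A set $B\subseteq_\delta[n]$ is good with probability at least $e^{-\sqrt n}$, by
Claim~\ref{claim:induction}. It is larger than $2\delta n$ with probability at most
$e^{-\delta n/3}<e^{-\sqrt n}$, by Chernoff's bound. So some $B$ of size at most $2\delta n$ is $b$-good for
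some $b$, and then $\E_R[1-\val_b(f,B\cup R)]\leq\eps/2$. By Markov's inequality, used twice, there is $R$
of size at most $3\delta n$ with $\val_b(f,B\cup R)\geq1-\eps$. Finally,
$|B\cup R|\leq5\delta n\leq20C_3n/(\log n)^{2/(2k-1)}$.\qed

\section{Matching protocols}\label{sec:protocols}
We show that one round can shrink the set of players from $n$ to about $n^{O(\beta)}$, while nearly
preserving the fraction $\beta$ of bad players. For $\beta\in(0,1/2)$ let
\[
\kappa=\log_2\frac1{1-\beta},\qquad\alpha(\beta)=\frac{2\kappa}{1+\kappa}.
\]
The function $\alpha$ is increasing, $\alpha(\beta)<1$, and $\alpha(\beta)\leq4\beta$. In the next two
lemmas $n$ is larger than an absolute constant.

\subsection{Selecting a committee in one round}
\begin{lemma}\label{lem:cnf}
Let $a=576\,n^{\alpha(\beta)}\log^4n$. There is $A\subseteq\cube$ with $\mu(A)\geq e^{-a}$ such that
$\mu(A^B)\leq n^{-3}$ for all $|B|\leq\beta n$.
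\end{lemma}
\begin{proof}
Let $w$ be the largest integer with $2^{(1+\kappa)w}\leq n/\log^4n$. Then $w\geq4$, and
$N=\lfloor n/w^2\rfloor$ is at least $n/(5\log^2n)$. A \emph{random family} consists of $N$ disjoint groups
of $w$ players, drawn one player at a time without replacement. It uses at most $n/w$ players.

Fix $B$. Given the earlier groups, each group avoids $B$ with probability at least
\[
(1-\beta-1/w)^w\geq(1-\beta)^w(1-2/w)^w\geq2^{-\kappa w}/16=:\theta .
\]
By Chernoff's bound, at least $\theta N/2$ groups avoid $B$, except with probability $e^{-\theta N/8}$. Take
$u=\lceil8n/(\theta N)\rceil$ independent families. They all fail for $B$ with probability at most $e^{-n}$.
So we can fix them in such a way that for every $|B|\leq\beta n$, some family has at least $\theta N/2$
groups that avoid $B$.

Let $A$ be the event that each of the $uN\leq9n/\theta$ groups contains a $+1$. By the Harris inequality,
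\[
\mu(A)\geq(1-2^{-w})^{uN}\geq\exp\big(-288\,n\,2^{-(1-\kappa)w}\big)\geq e^{-a},
\]
where we used $2^w\geq\frac12(n/\log^4n)^{1/(1+\kappa)}$. If $x\in A^B$, then every group that avoids $B$
contains a $+1$ of $x$. The groups in one family are disjoint, so
\[
\mu(A^B)\leq(1-2^{-w})^{\theta N/2}\leq\exp\big(-N2^{-(1+\kappa)w}/32\big)
\leq\exp(-\log^2n/160)\leq n^{-3}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:committee}
Let $\zeta\in(0,1]$, and let $n'$ be an integer with
$1800\,n^{\alpha(\beta)}\log^4n/(\beta\zeta^2)\leq n'\leq n$. There is a one-round protocol that outputs a
set $T$ of $n'$ players and has the following property. For every $|B|\leq\beta n$ and every strategy of
$B$, we have $|T\cap B|\leq(1+\zeta)\beta n'$ with probability at least $1-n^{-2}$.
\end{lemma}
\begin{proof}
Take $A$ and $a$ from Lemma~\ref{lem:cnf}, and let $Z=\lceil ne^a\rceil$. A shift of $A$ is its
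coordinatewise product with a point of the cube. A fixed point is missed by $Z$ independent uniform shifts
with probability at most $e^{-n}$. So there are shifts $A_1,\dots,A_Z$ that cover the cube. Each of them
satisfies the conclusion of Lemma~\ref{lem:cnf}.

Choose independent uniform sets $T_1,\dots,T_Z\subseteq[n]$ of size $n'$. Call $s\in[Z]$ \emph{bad} for $B$
if $|T_s\cap B|>(1+\zeta)\beta n'$. By Chernoff's bound for sampling without replacement, this has
probability at most $p=e^{-\zeta^2\beta n'/3}$, and the choice of $n'$ gives $Zp\leq1/e$. So for a fixed $B$,
at least $n$ indices are bad with probability at most $(Zp)^n\leq e^{-n}$. We can therefore fix the sets so
that every $|B|\leq\beta n$ has fewer than $n$ bad indices.

On the transcript $x$, output $T_s$ for the first $s$ with $x\in A_s$. The coalition can obtain the index
$s$ only if the honest bits place $x$ in $A_s^B$, which has probability at most $n^{-3}$. A union bound
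over the bad indices completes the proof.
\end{proof}

\subsection{Any number of rounds: proof of Theorem~\ref{thm:protocol}}
Let $c>0$ be small enough in terms of $\eps$, and put
\[
\delta=c(\log n)^{-2/(2k-1)}\leq c,\qquad y_*=\sqrt{\eps/(8C_{\rm AL}\delta)} .
\]
If $\delta n<1$, there are no bad players and one player's bit will do. So assume $n\geq1/\delta$.

Start with the committee $[n]$, and put $n_0=n$ and $\beta_0=\delta$. Write $y_j=\log n_j$. As long as
$y_j>y_*$, run Lemma~\ref{lem:committee} on the current committee, with $\beta=\beta_j$, $\zeta=1/y_j$ and
new size
\[
n_{j+1}=\lceil1800\,n_j^{8\delta}y_j^6/\delta\rceil,
\]
and put $\beta_{j+1}=(1+1/y_j)\beta_j$. Then run the function of Theorem~\ref{thm:AL} on the last committee.

We have $y_{j+1}\leq8\delta y_j+6\log y_j+\log(3600/\delta)$. For small $c$, the last two terms sum to at
most $\delta y_j$ when $y_j\geq\delta^{-2}$, and to at most $y_*/4$ otherwise. Hence
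\begin{equation}\label{eq:shrink}
y_{j+1}\leq\max\{16\delta y_j,\;y_*/2\}\leq y_j/2 .
\end{equation}
It follows that $\sum_j1/y_j\leq2/y_*$, where the sum is over the selection rounds. So
$\delta\leq\beta_j\leq2\delta$ and $\alpha(\beta_j)\leq8\delta$ throughout, and the hypotheses of
Lemma~\ref{lem:committee} hold at each step. Moreover,
\[
(16\delta)^{k-1}\log n=(16c)^{k-1}\sqrt{c/\delta}\leq y_*,
\]
so by~\eqref{eq:shrink} there are at most $k-1$ selection rounds.

Some selection round fails with probability at most $\sum_jn_j^{-2}\leq2/y_*\leq\eps/4$. If none fails, at
most a $2\delta$ fraction of the last committee is bad. Its size is between $1/\delta$ and $e^{y_*}$. So by
Theorem~\ref{thm:AL}, each outcome then has probability at most
$\frac12+\frac\eps4+2C_{\rm AL}\delta y_*^2=\frac12+\frac\eps2$.\qed

\subsection{Linear coalitions: proofs of Theorem~\ref{thm:rounds} and Corollary~\ref{cor:leader}}
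\paragraph{Lower bounds.}
If a $k$-round protocol is as in Theorem~\ref{thm:rounds}, then Theorem~\ref{thm:attack} gives
$(\log n)^{2/(2k-1)}<C/\beta$. Hence $k\geq\log\log n/\log(C/\beta)$. Next, suppose that a $k$-round
protocol elects an honest leader with probability at least $\eps$. Add a round, and let the outcome be the
leader's bit in it. No coalition forces an outcome with probability above $1-\eps/2$, so again
$k=\Omega(\log\log n)$.

\paragraph{Upper bounds.}
Fix $\beta'\in(\beta,1/2)$ and $\omega\in(\alpha(\beta'),1)$, and let $n_*$ be large in terms of these
constants. While the committee has size $n_j>n_*$, apply Lemma~\ref{lem:committee} with
$\zeta=1/\log n_j$ and $n_{j+1}=\lfloor n_j^\omega\rfloor$. This takes $O(\log\log n)$ rounds. We have
$\sum_j1/\log n_j\leq1/((1-\omega)\log n_*)$, which is small. So the bound on the bad fraction stays in
$[\beta,\beta']$, the lemma applies at every step, and all steps succeed with probability at least $1/2$.
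In that case the last committee has at most $n_*$ members and a strict honest majority.

To flip a coin, take a majority vote in this committee. For each $b$, all of its honest members vote for
$b$ with probability at least $2^{-n_*}$. So each outcome has probability at least $2^{-n_*-1}$, and
Theorem~\ref{thm:rounds} holds with $\eps_0=2^{-n_*-2}$.

To elect a leader, take $\lceil\log_2n_*\rceil$ majority votes, and read them as the name of a committee
member. With probability at least $2^{-n_*\lceil\log_2n_*\rceil}$, the honest members unanimously spell the
name of a fixed honest member.\qed

\begin{thebibliography}{99}
\bibitem{AL} M.~Ajtai and N.~Linial. The influence of large coalitions. \emph{Combinatorica},
13(2):129--145, 1993.

\bibitem{AN} N.~Alon and M.~Naor. Coin-flipping games immune against linear-sized coalitions.
\emph{SIAM J. Comput.}, 22(2), 1993.

\bibitem{BL} M.~Ben-Or and N.~Linial. Collective coin flipping, robust voting schemes and minima of
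Banzhaf values. In \emph{FOCS 1985}, pages 408--416.

\bibitem{BN} R.~Boppana and B.~Narayanan. Perfect-information leader election with optimal resilience.
\emph{SIAM J. Comput.}, 29(4), 2000.

\bibitem{BKK} J.~Bourgain, J.~Kahn, and G.~Kalai. Influential coalitions for Boolean functions I:
Constructions. \emph{Theory of Computing}, 20(4):1--13, 2024.

\bibitem{BK} J.~Bourgain and G.~Kalai. Influences of variables and threshold intervals under group
symmetries. \emph{Geom. Funct. Anal.}, 7(3):438--461, 1997.

\bibitem{CG} E.~Chattopadhyay and M.~Gurumukhani. A resolution of Friedgut's conjecture on influential
coalitions. arXiv:2609.16401, 2026.

\bibitem{CGRS} E.~Chattopadhyay, M.~Gurumukhani, N.~Ringach, and R.~A. Servedio. Improved bounds for coin
flipping, leader election, and random selection. arXiv:2504.01856, 2025.

\bibitem{FS} D.~Falik and A.~Samorodnitsky. Edge-isoperimetric inequalities and influences.
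\emph{Combin. Probab. Comput.}, 16(5), 2007.

\bibitem{Feige} U.~Feige. Noncryptographic selection protocols. In \emph{FOCS 1999}.

\bibitem{FHHHZ} Y.~Filmus, L.~Hambardzumyan, H.~Hatami, P.~Hatami, and D.~Zuckerman. Biasing Boolean
functions and collective coin-flipping protocols over arbitrary product distributions.
arXiv:1902.07426, 2019.

\bibitem{Friedgut} E.~Friedgut. Small influential coalitions in $[0,1]^n$ via the junta theorem.
arXiv:2610.03086, 2026.

\bibitem{Gross} L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.}, 97(4):1061--1083, 1975.

\bibitem{IV} P.~Ivanov and E.~Viola. Resilient functions: Optimized, simplified, and generalized.
arXiv:2406.19467, 2024.

\bibitem{KKL} J.~Kahn, G.~Kalai, and N.~Linial. The influence of variables on Boolean functions. In
\emph{FOCS 1988}, pages 68--80.

\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long, and D.~Minzer. Hypercontractivity for global functions
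and sharp thresholds. \emph{J. Amer. Math. Soc.}, 37, 2024.

\bibitem{KKLMS} E.~Kelman, G.~Kindler, N.~Lifshitz, D.~Minzer, and M.~Safra. Towards a proof of the
Fourier--Entropy Conjecture? \emph{Geom. Funct. Anal.}, 30, 2020. Preprint, 2019.

\bibitem{Lautemann} C.~Lautemann. BPP and the polynomial hierarchy. \emph{Inform. Process. Lett.},
17(4), 1983.

\bibitem{Meka} R.~Meka. Explicit resilient functions matching Ajtai--Linial. arXiv:1509.00092, 2015.

\bibitem{ODonnell} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Rossignol} R.~Rossignol. Threshold for monotone symmetric properties through a logarithmic
Sobolev inequality. \emph{Ann. Probab.}, 34(5), 2006.

\bibitem{Rothaus} O.~S. Rothaus. Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger
operators. \emph{J. Funct. Anal.}, 42, 1981.

\bibitem{RSZ} A.~Russell, M.~Saks, and D.~Zuckerman. Lower bounds for leader election and collective
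coin-flipping in the perfect information model. \emph{SIAM J. Comput.}, 31(6), 2002.

\bibitem{RZ} A.~Russell and D.~Zuckerman. Perfect information leader election in $\log^*n+O(1)$ rounds.
\emph{J. Comput. Syst. Sci.}, 63(4), 2001.

\bibitem{Saks} M.~Saks. A robust noncryptographic protocol for collective coin flipping.
\emph{SIAM J. Discrete Math.}, 2(2), 1989.

\bibitem{SV} M.~Santha and U.~V. Vazirani. Generating quasi-random sequences from semi-random sources.
\emph{J. Comput. Syst. Sci.}, 33(1), 1986.

\bibitem{Talagrand} M.~Talagrand. On Russo's approximate zero-one law. \emph{Ann. Probab.}, 22(3), 1994.

\bibitem{Zuckerman} D.~Zuckerman. Randomness-optimal oblivious sampling.
\emph{Random Structures Algorithms}, 11(4), 1997.
\end{thebibliography}
\end{document}
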